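\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{tw}{Theorem}[section]
\newtheorem{prop}[tw]{Proposition}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{cor}[tw]{Corollary}
\theoremstyle{remark}
\newtheorem{uw}[tw]{Remark}
\newtheorem{ex}[tw]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Aug}{\overline{\mathcal{T}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Relations between powers of Dehn twists]
{Relations between powers of Dehn twists:\\ a bound independent of the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the group generated by the $N$-th powers of all Dehn twists on a
surface $S$. Dahmani proved that $K$ is defined by the obvious conjugation
relations if $S$ is orientable and $N$ is a multiple of a certain number
depending on $S$. We prove this for every $N\geq 300$ on every surface,
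orientable or not, of finite or infinite type. This confirms a conjecture of
Funar for these exponents in all genera. The conjecture is false for $N\leq 5$.
\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a surface and let $\M(S)$ be its mapping class group. For an
essential two-sided simple closed curve $a$ we write $t_a$ for the Dehn twist
about $a$. Fix $N\geq1$, put $z_a=t_a^N$, and let $K$ be the subgroup generated
by all the $z_a$. These elements satisfy the \emph{conjugation relations}
\begin{equation}\label{eq:conj}
 z_az_bz_a^{-1}=z_{z_a(b)}^{\pm1}.
\end{equation}
The sign records whether $z_a$ respects the chosen directions of twisting. On
an oriented surface we use right twists and the sign is $+$. If $a$ and $b$ are
disjoint, then \eqref{eq:conj} says that $z_a$ and $z_b$ commute.

Ivanov (Question 12 of \cite{Ivanov}) asked whether high powers of Dehn twists
satisfy any other relations, which are usually called \emph{deep}. The main
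known result is the following.

\begin{tw}[Dahmani \cite{Dahmani}]
For every closed orientable surface $S$ there is a number $N_0(S)$ such that
\eqref{eq:conj} is a presentation of $K$ whenever $N$ is a multiple of $N_0(S)$.
\end{tw}

The number $N_0(S)$ is not explicit, and the proof uses a colouring of curves
\cite{BBF} in which the number of colours grows with the genus. Funar
(Section~1 of \cite{Funar}) conjectured that the exponent need not grow at all.
He predicted that \eqref{eq:conj} is a presentation, and that $H_1(K)$ is not
finitely generated, for $N\geq4$ in genus at least $2$ and for $N\geq3$ in
genus at least $4$.

Our aim is to remove the dependence on the surface. We prove both predictions
for all $N\geq300$ and all genera: see Theorem \ref{thm:main} and Corollary
\ref{cor:H1}. The presentation is valid also on nonorientable surfaces and on
surfaces of infinite type. In fact it holds for any set of curves which is
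invariant under the corresponding powers of twists. By contrast, in the
theorems of Koberda \cite{Koberda} and Seo \cite{Seo} on right-angled Artin
subgroups the exponent depends on the curves. As an application, a single
orbifold order along the boundary makes the Deligne--Mumford compactifications
aspherical in all genera at once (Theorem \ref{thm:DM}). We do not find the best
bound. The presentation fails for $N\leq5$, and the exponents $6\leq N<300$
remain undecided.

A construction similar to ours appears in Stukow's paper \cite{Stukow} on two twists on a
nonorientable surface. There Ishida's ping-pong inequality between intersection
numbers \cite{Ishida} is destroyed by cancellation. Stukow repairs it by
following the \emph{double segments} in which a curve passes through the
twisting curve, and by studying which of them can be joined by a sequence of
adjacent ones. We use sequences of double segments to measure twisting about a
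curve \emph{modulo the powers of twists about curves disjoint from it}. This
measurement is exactly invariant under commuting generators, so it does not
matter how many of them there are.

Three ideas are borrowed. Lemma \ref{lem:delta}(3) is a version of
Behrstock's inequality \cite{Behrstock}. Building a normal subgroup by
successive amalgamations is the windmill method of \cite{DGO,Dahmani,CMM}.
Closing up a path by bending it at its vertices comes from \cite{DHS}.

Section \ref{sec:pre} fixes the notation and sets up an induction. Two examples
in Section \ref{sec:ex} show what can go wrong. Section \ref{sec:seg} introduces
the measurement of twisting. In Sections \ref{sec:tower} and \ref{sec:gate} we
build $K$ by adding one generator at a time, and in Section \ref{sec:loop} we
prove the statement that carries the induction to the next surface. The main
theorem is in Section \ref{sec:main}, and moduli spaces are treated in
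Section \ref{sec:DM}.

\section{Preliminaries}\label{sec:pre}
Except in Corollary \ref{cor:inf}, $S$ is a compact surface, possibly
disconnected or nonorientable, whose components have negative Euler
characteristic. Punctures are replaced by boundary components, and isotopies
need not fix the boundary pointwise. Fix a hyperbolic metric with geodesic
boundary.

A \emph{circle} is a simple closed geodesic in the interior of $S$. An
\emph{arc} is a simple geodesic segment orthogonal to $\partial S$ at both
ends. We identify circles and arcs with their isotopy classes, so that $\M(S)$
acts on them. Let $I(x,y)$ be the number of transverse intersection points of
$x$ and $y$. For $x\neq y$ this is the geometric intersection number. We say
that $x$ \emph{crosses} $y$ if $I(x,y)>0$, and \emph{misses} $y$ otherwise. In
particular, $x$ misses itself.

A \emph{system} is a finite set of circles and arcs, any two of which intersect
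at most once. A single circle or arc is a system, and we extend $I$ to systems
additively. Fix a system $X$ which cuts $S$ into discs. On a component with
boundary we can take disjoint arcs. On a closed component we can take a chain
of circles, the last of which is one-sided in the nonorientable case. Every
circle crosses $X$, and for each $L$ only finitely many circles $e$ satisfy
$I(X,e)\leq L$.

A \emph{twisting family} is a set $\F$ of two-sided circles together with
integers $N_e\geq300$, $e\in\F$, such that the elements $z_e=t_e^{N_e}$
preserve $\F$ and the function $e\mapsto N_e$. From now on $\F$ is a twisting
family and
\[K=\gen{z_e: e\in\F}.\]
For $e\in\F$, let $\F_e$ be the set of circles in $\F\setminus\{e\}$ that miss
$e$, and put
\[H_e=\gen{z_f:f\in\F_e}\subseteq K.\]
The group $H_e$ fixes $e$ and commutes with $t_e$. The set $\F_e$ is a twisting
family on the surface $S_e$ obtained by cutting $S$ along $e$.

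A \emph{loop of length} $m\geq1$ is a sequence of arcs $x_0,\dots,x_m$ together
with an element $g\in K$, its \emph{holonomy}, such that
\[I(x_i,x_{i+1})\leq2\quad\text{and}\quad x_m=gx_0.\]
Suppose that $f\in\F$ misses $x_i$, and let $j\in\mathbb Z$. Replacing $x_l$ by
$z_f^jx_l$ for all $l\geq i$, and $g$ by $z_f^jg$, we get another loop. We call
this operation a \emph{bending along} $f$.

We will prove the following two statements together.
\begin{itemize}
 \item[(P)] The relations \eqref{eq:conj}, for $a,b\in\F$, form a presentation
 of $K$.
 \item[(L)] Every loop of length less than $100$ can be changed by finitely
 many bendings into a loop with trivial holonomy.
\end{itemize}
The proof is by induction on the largest number of pairwise disjoint circles in
$S$. If there are no circles, both statements are trivial. Thus, until the
induction is completed in Section \ref{sec:main}, \emph{we assume} (P)
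\emph{and} (L) \emph{for $(S_e,\F_e)$, for every $e\in\F$}.

\section{Two warning examples}\label{sec:ex}
Let $S$ be closed and orientable of genus at least $2$. Let $a,b$ be circles
with $I(a,b)=1$, and let $c$ bound a regular neighbourhood of $a\cup b$.

\begin{ex}\label{ex:small}
Let $N\leq5$. The group $\gen{t_a,t_b}$ is a quotient of the braid group $B_3$
and contains $t_c=(t_at_b)^6$. By Coxeter \cite{Coxeter}, the quotient of $B_3$
by the normal closure of the $N$-th power of a standard generator is finite.
Hence, for some $k>0$, the element $(t_c^N)^k$ is a product of elements
$t_d^{\pm N}$ with $d$ nonseparating. The relations \eqref{eq:conj} preserve the
total exponent of the generators with separating circles. So this relation is
deep, and the presentation conjectured by Funar is false for $N\leq5$.
\end{ex}

\begin{ex}\label{ex:drift}
Let $N\geq3$. The element $h=t_a^Nt_b^N$ acts on the homology of the one-holed
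torus with trace $2-N^2<-2$. It reverses its eigendirections, so its fractional
Dehn twist coefficient at $c$ is an odd multiple of $1/2$. Thus the powers of
$h$ twist arbitrarily many times around $c$, although $a$ and $b$ miss $c$.
\end{ex}

The second example shows that, however large $N$ is, the usual twisting number
of $t_c^N$ about $c$ can be cancelled by generators that commute with $t_c^N$.
For this reason we measure twisting differently.

\section{Double segments}\label{sec:seg}
Let $e\in\F$. Choose a lift $\tilde e$ of $e$ to the universal cover of its
component, and a generator $\tau$ of the stabiliser of $\tilde e$ in the deck
group. The preimage of $e$ cuts the cover into convex pieces. Let $U^-,U^+$ be
the two closed pieces adjacent to $\tilde e$, and let $B^\pm$ be the set of
boundary lines of $U^\pm$ other than $\tilde e$. Order $B^\pm$ linearly in the
direction of $\tau$. Then $\tau$ preserves the order, $b<\tau b$, and every
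$\tau$-orbit is unbounded in both directions.

Call $b\in B^\pm$ \emph{simple} if the common perpendicular of $\tilde e$ and
$b$ projects to an arc $\alpha(b)$ of $S_e$. A \emph{double segment at} $e$ is a
pair $(b^-,b^+)\in B^-\times B^+$ of simple lines, taken up to the diagonal
action of $\tau$.

A system $x$ determines a double segment at each of its $I(x,e)$ crossings with
$e$. Namely, lift the crossing to $\tilde e$. The lifted strand meets
$U^-\cup U^+$ in a geodesic segment, and the ends of this segment lie on simple
lines $b^-$ and $b^+$. We say that the geodesic segment \emph{represents}
$(b^-,b^+)$. Its halves project to the two segments of $x$ that start at the
crossing, as in \cite{Stukow}.

Two double segments are \emph{close} if they have representatives $(b^-,b^+)$
and $(d^-,d^+)$ such that, for both signs,
\[I(\alpha(b^\pm),\alpha(d^\pm))\leq2\quad\text{and}\quad
 b^\pm\leq d^\pm\leq\tau^3b^\pm.\]
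This relation is reflexive and symmetric, and it does not depend on the choices
of $\tilde e$ and $\tau$. An element $g\in K$ takes double segments at $e$ to
double segments at $ge$, preserves closeness, and takes the double segments of
$x$ to those of $gx$. The twist $t_e$ acts by
$(b^-,b^+)\mapsto(b^-,\tau^{\pm1}b^+)$.

\begin{lem}\label{lem:close}
Let $p$ and $q$ be double segments at $e$ of circles or arcs $x$ and $y$. If the
interior of a segment representing $p$ crosses the preimage of $y$ at most
twice, then $p$ and $q$ are close.
\end{lem}
\begin{proof}
The bound on intersection numbers is clear. Let $p=(b^-,b^+)$, and take the
smallest representative $(d^-,d^+)$ of $q$ with $d^\pm\geq b^\pm$. By symmetry
we may assume $d^-<\tau b^-$. Suppose that $d^+>\tau^3b^+$. Then for $n=1,2,3$
we have $\tau^{-n}d^-<b^-$ and $\tau^{-n}d^+>b^+$. So three disjoint segments
representing $q$ cross the segment representing $p$, a contradiction.
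\end{proof}

Let $\bar d(p,q)$ be the least $m$ for which there is a sequence
$p=p_0,\dots,p_m\in H_eq$ with consecutive terms close (or $\infty$ if there is
none). This is a pseudometric. For systems $x,y$ crossing $e$, put
\[\delta_e(x,y)=\max\bar d(p,q),\]
where $p$ and $q$ run over the double segments of $x$ and $y$ at $e$.

\begin{lem}\label{lem:delta}
The following hold for systems that cross $e$.
\begin{enumerate}
 \item $\delta_e$ is symmetric and satisfies the triangle inequality. For
 $g\in K$ and $h\in H_e$ we have
 $\delta_{ge}(gx,gy)=\delta_e(x,y)=\delta_e(x,hy)$.
 \item $\delta_e(x,y)\leq1$ if $x=y$, or if $x,y$ are disjoint circles, or if
 $x,y$ are arcs with $I(x,y)\leq2$.
 \item If $a$ is a circle and $I(x,a)\leq I(x,e)$, then $\delta_e(x,a)\leq2$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from the definitions. The interior of a representing segment
covers each point of a circle at most twice, and each point of an arc at most
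once. So (2) follows from Lemma \ref{lem:close}.

For (3), note that the interiors of all the $I(x,e)$ representing segments of
$x$ together cover each point of each component of $x$ at most twice. Hence one
of them crosses the preimage of $a$ at most twice. Its double segment is close
to every double segment of $a$ by Lemma \ref{lem:close}, and to every double
segment of $x$ by (2).
\end{proof}

We will often use (3) in the form
\begin{equation}\label{eq:B}
 \delta_e(x,a)>2\quad\Longrightarrow\quad I(x,e)<I(x,a).
\end{equation}
The next proposition is the only place where the inductive hypothesis is used.

\begin{prop}\label{prop:rot}
If a system $x$ crosses $e\in\F$ and $|k|\geq4$, then
\[\delta_e(x,t_e^kx)\geq\min\{100,|k|/3\}.\]
In particular, $\delta_e(x,hz_e^jx)\geq100$ for $h\in H_e$ and $j\neq0$.
\end{prop}
\begin{proof}
Let $K'\subseteq\M(S_e)$ be the group of the twisting family $\F_e$. For
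$f\in\F_e$, the lift of $z_f$ that fixes $\tilde e$ pointwise permutes $B^\pm$,
preserves the order and commutes with $\tau$. It fixes each simple line $b$ for
which $\alpha(b)$ misses $f$. The conjugation relations of $\F_e$ are realised
by isotopies supported away from $e$. By (P) for $S_e$, these permutations
therefore define an action of $K'$ on $B^\pm$, and $\alpha$ is equivariant.

Let $p_0,\dots,p_m=ht_e^kp_0$ be a sequence of double segments with consecutive
terms close, where $h\in H_e$ and $1\leq m<100$. It suffices to show that
$|k|\leq3m$. Choose representatives $(b_i^-,b_i^+)$ successively so that
\begin{equation}\label{eq:steps}
 b_i^\pm\leq b_{i+1}^\pm\leq\tau^3b_i^\pm.
\end{equation}
Write $h$ as a word in the generators of $H_e$, and let $h'\in K'$ be given by
the same word. Then
\begin{equation}\label{eq:end}
 b_m^\pm=\tau^{k_\pm}h'b_0^\pm,\qquad\text{where }|k_+-k_-|=|k|.
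\end{equation}

The arcs $\alpha(b_i^+)$ form a loop in $S_e$ with holonomy $h'$. Whenever we
bend it at $\alpha(b_i^+)$ by $z_f^j$, let us also apply $z_f^j$ to the lines
$b_l^+$, $l\geq i$. Since $z_f$ fixes $b_i^+$, the conditions \eqref{eq:steps}
and \eqref{eq:end} for the sign $+$ remain true, with the new holonomy and the
same $k_+$. By (L) for $S_e$ we can make the holonomy trivial. Then
$b_0^+\leq\tau^{k_+}b_0^+\leq\tau^{3m}b_0^+$, so $0\leq k_+\leq3m$. A separate
sequence of bendings gives $0\leq k_-\leq3m$. Hence $|k|\leq3m$.
\end{proof}

A \emph{zigzag} is a finite or infinite sequence $(a_s)$ in $\F$ in which
consecutive terms cross and the \emph{angle} $\delta_{a_s}(a_{s-1},a_{s+1})$ at
every interior term is greater than $4$. The following is our ping-pong
inequality. It applies equally to the reversed sequence.

\begin{lem}\label{lem:pp}
Let $(a_s)$ be a zigzag and let $x$ be a system that crosses $a_s$. Then
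\[I(x,a_{s-1})\leq I(x,a_s)\quad\Longrightarrow\quad
 I(x,a_s)<I(x,a_{s+1})<I(x,a_{s+2})<\cdots\]
\end{lem}
\begin{proof}
We have $\delta_{a_s}(x,a_{s-1})\leq2$, hence $\delta_{a_s}(x,a_{s+1})>2$. Apply
\eqref{eq:B} and repeat.
\end{proof}

\section{Towers of circles}\label{sec:tower}
For a sequence $c_1,\dots,c_n$ in $\F$ and $0\leq m\leq n$, put
\[K_m=\gen{z_{c_1},\dots,z_{c_m}},\qquad W_m=K_m\{c_1,\dots,c_m\}.\]
Thus $z_e\in K_m$ for $e\in W_m$. For $m\geq1$, let $C_m$ be the stabiliser of
$c_m$ in $K_{m-1}$. We call the sequence a \emph{tower} if for $1\leq m\leq n$:
\begin{itemize}
 \item[(T1)] $c_m\notin W_{m-1}$, $C_m\subseteq H_{c_m}$, and any two distinct
 circles of $K_{m-1}c_m$ cross;
 \item[(T2)] $\delta_{c_m}(X,x)\leq12$ for every
 $x\in K_{m-1}\{X,c_1,\dots,c_m\}$ that crosses $c_m$.
\end{itemize}
In this section we fix a tower.

A \emph{cell of level} $m$ is a coset $A=gK_{m-1}$ with $g\in K_n$. Its
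\emph{members} are the systems in $A\{X,c_1,\dots,c_m\}$, and its \emph{walls}
are the circles in $Ac_m$. The \emph{neighbours} of $A$ across a wall $e$ are
the cells $z_e^jA$ with $j\neq0$. If $e=vc_m$ with $v\in A$, we put
$X_{A,e}=vX$. By (T1) this system is well defined up to $H_e$, which does not
affect $\delta_e$. By (T2) and Proposition \ref{prop:rot},
\begin{equation}\label{eq:cell}
 \delta_e(X_{A,e},x)\leq12,\qquad \delta_e(X_{A,e},X_{A',e})\geq100
\end{equation}
for every member $x$ of $A$ crossing $e$ and every neighbour $A'$ across $e$. In
particular, if $x'$ is a member of $A'$ crossing $e$, then
\begin{equation}\label{eq:76}
 \delta_e(x,x')\geq76.
\end{equation}

\begin{lem}\label{lem:amalgam}
We have $K_m=K_{m-1}*_{C_m}(C_m\times\gen{z_{c_m}})$, and
$C_m\times\gen{z_{c_m}}$ is the stabiliser of $c_m$ in $K_m$.
\end{lem}
\begin{proof}
By (T1), the abstract amalgam $K_{m-1}*_{C_m}(C_m\times\mathbb Z)$ maps onto
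$K_m$. This labels the two kinds of vertices of its Bass--Serre tree
\cite{Serre} by cells and by circles. Let $e_0,A_0,e_1,\dots,A_{r-1},e_r$ be the
labels along an embedded path, $r\geq1$. Then $e_s,e_{s+1}$ are distinct walls
of $A_s$, and $A_{s-1},A_s$ are neighbours across $e_s$. By (T1) and
\eqref{eq:76}, $(e_s)$ is a zigzag. Lemma \ref{lem:pp} with $x=e_0$ shows that
$e_r$ crosses $e_0$.

Hence an element of the amalgam that fixes $c_m$ lies in $C_m\times\mathbb Z$.
This applies to the kernel of the map onto $K_m$. But $C_m\times\mathbb Z$
embeds by Proposition \ref{prop:rot}.
\end{proof}

Let $T_m$ be this tree. Its vertices are the cells of level $m$ contained in
$K_m$ and the circles of $K_mc_m$. The group $\gen{z_e}$ permutes the cells
adjacent to a vertex $e$ simply transitively.

For $1\neq g\in K_n$, let $\|g\|_n$ be the lexicographically smallest pair
$(m,r)$ of positive integers such that $g$ is conjugate in $K_n$ to an element
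\begin{equation}\label{eq:word}
 w=u_1z^{j_1}u_2z^{j_2}\cdots u_rz^{j_r},\qquad z=z_{c_m},\quad u_i\in K_{m-1}.
\end{equation}
Put $\|1\|_n=(0,0)$. In a smallest expression all $j_i$ are nonzero, and there
are two cases.
\begin{itemize}
 \item[(a)] $r=1$ and $u_1\in C_m$. We call $e=c_m$ the \emph{pivot} of $w$.
 Here $w\in H_ez_e^{j_1}$.
 \item[(b)] No $u_i$ lies in $C_m$. Then $w$ translates a line in $T_m$. We call
 the circles $e_s$, $s\in\mathbb Z$, on this line the \emph{pivots} of $w$. They
 satisfy
 \[e_0=c_m,\qquad e_s=u_1z^{j_1}\cdots u_sc_m\ \ (1\leq s\leq r),\qquad
 we_s=e_{s+r},\]
 and they form a zigzag with angles at least $76$.
\end{itemize}
If $g=vwv^{-1}$, the pivots of $g$ are the images under $v$ of the pivots of
$w$. They form a $g$-invariant subset of $W_n$. Multiplying $w$ on the left by
a suitable power of $z_{e_s}$ deletes the syllable $z^{j_s}$, and similarly in
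case (a). Conjugating by powers of $g$, we obtain:
\begin{equation}\label{eq:reduce}
 \text{for every pivot $e$ of $g$ there is $j$ with }\|z_e^jg\|_n<\|g\|_n.
\end{equation}

For a set $E$ of circles, let $K_n(E)$ be the subgroup of $K_n$ that fixes each
circle of $E$.

\begin{lem}\label{lem:stab}
If $1\neq g\in K_n$ and $g^ky=y$ for a circle $y$ and some $k\geq1$, then $y$
misses all pivots of $g$. The group $K_n(E)$ is generated by the elements $z_e$
such that $e\in W_n$ misses every circle of $E$.
\end{lem}
\begin{proof}
In case (a) the first claim follows from Proposition \ref{prop:rot}. In case (b)
the sequence $I(y,e_s)$ is periodic, and by Lemma \ref{lem:pp} its maximum
cannot be positive. The second claim follows from the first by
\eqref{eq:reduce} and induction on $\|g\|_n$.
\end{proof}

For circles $y,y'$ in one $K_n$-orbit, put
$\|y,y'\|_n=\min\{\|g\|_n: g\in K_n,\ gy=y'\}$.

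\begin{lem}\label{lem:sep}
Let $y\neq y'$ be circles in one $K_n$-orbit. Then there are a circle $f\in W_n$
crossing both of them and an integer $j$ such that
\[\delta_f(y,y')\geq36\quad\text{and}\quad\|y,z_f^jy'\|_n<\|y,y'\|_n.\]
In particular, $y$ crosses $y'$.
\end{lem}
\begin{proof}
Let $g$ realise the minimum. By \eqref{eq:reduce}, every pivot of $g$ crosses
$y'$. As the set of pivots is $g$-invariant, every pivot crosses all the circles
$g^iy$. It remains to find a pivot $f$ with $\delta_f(y,gy)\geq36$. In case (a)
we use Proposition \ref{prop:rot}.

In case (b), choose $s$ minimising $I(y,e_s)$. By Lemma \ref{lem:pp},
$I(y,e_l)$ is nonincreasing for $l\leq s$ and nondecreasing for $l\geq s$. Since
$ge_l=e_{l+r}$ and $r\geq1$, we get
\[I(gy,e_{s+1})\leq I(gy,e_s),\qquad I(g^{-1}y,e_{s-1})\leq I(g^{-1}y,e_s).\]
Hence $\delta_{e_s}(g^{-1}y,gy)\geq76-4=72$. So one of the numbers
$\delta_{e_s}(y,gy)$ and $\delta_{e_s}(g^{-1}y,y)=\delta_{ge_s}(y,gy)$ is at
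least $36$. The last claim follows from Lemma \ref{lem:delta}(2).
\end{proof}

\section{Gates and the construction of a tower}\label{sec:gate}
We have to extend towers without increasing the constant in (T2). To do so, we
attach to each circle certain translates of $X$ from which it is seen
efficiently.

Fix a tower $c_1,\dots,c_n$, a circle $y$ and a number $\rho\leq50$. A wall $e$
of a cell $A$ is a \emph{$\rho$-exit} from $A$ towards $y$ if $e$ crosses $y$
and
\[\delta_e(X_{A',e},y)<\rho\]
for some neighbour $A'$ of $A$ across $e$. An element $g\in K_n$ is a
\emph{$\rho$-gate} for $y$ if none of the cells $gK_{m-1}$, $1\leq m\leq n$, has
a $\rho$-exit towards $y$. If $g$ is a $\rho$-gate for $y$ and $v\in K_n$, then
$vg$ is a $\rho$-gate for $vy$. By \eqref{eq:cell},
\begin{equation}\label{eq:noexit}
 \text{if $\delta_e(x,y)\leq2$ for a member $x$ of $A$, then $e$ is not an exit
 from $A$.}
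\end{equation}

Suppose that $g$ is not a $\rho$-gate. Take the largest $m$ for which
$A=gK_{m-1}$ has a $\rho$-exit $e$, let $A'=z_e^jA$ be as in the definition, and
replace $g$ by $z_e^jg$. We call this a \emph{step}.

\begin{lem}\label{lem:steps}
Every sequence of steps is finite. In particular, $y$ has a $\rho$-gate.
\end{lem}
\begin{proof}
A step at level $m$ does not change the coset $gK_m$, so the levels of the steps
never increase. Consider two consecutive steps at the same level, from $A$ to
$A'$ across $e$ and from $A'$ to $A''$ across $e'$. Since $2\rho\leq100$,
\eqref{eq:cell} shows that $e'\neq e$. Thus $e$ is a member of $A'$ crossing
$e'$, and
\[\delta_{e'}(y,e)\geq100-12-\rho>2.\]
By \eqref{eq:B}, $I(y,e')<I(y,e)$. Hence there are finitely many steps at each
level.
\end{proof}

\begin{lem}\label{lem:two}
If $g,g'$ are $20$-gates for $c\in\F\setminus W_n$, then
$\delta_c(gX,g'X)\leq4$.
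\end{lem}
\begin{proof}
Let $m$ be smallest with $gK_m=g'K_m$. If $m=0$, then $g=g'$ and we are done.
Otherwise let
\[gK_{m-1}=A_0,\ e_1,\ A_1,\ \dots,\ e_r,\ A_r=g'K_{m-1}\]
be the embedded path in the tree $gT_m$. We use induction on $(m,r)$.

Suppose that some $e_i$ misses $c$. Then $z_{e_i}\in H_c$, because $e_i\neq c$.
Choose $j$ with $z_{e_i}^jA_i=A_{i-1}$, and replace $g'$ by $z_{e_i}^jg'$. This
is again a $20$-gate for $c$, the number $\delta_c(gX,g'X)$ is unchanged, and
$(m,r)$ decreases.

So assume that all $e_i$ cross $c$. As $e_1$ is not a $20$-exit from $A_0$, we
have $\delta_{e_1}(c,x)\geq20-12>2$ for every member $x$ of $A_1$ crossing
$e_1$. If $r\geq2$, then taking $x=e_2$ gives $I(c,e_1)<I(c,e_2)$. By Lemma
\ref{lem:pp} we get $I(c,e_{r-1})<I(c,e_r)$. The same argument at the other end
of the path gives the opposite inequality. Hence $r=1$.

Now take $x=g'X$. By \eqref{eq:B}, $I(g'X,e_1)<I(g'X,c)$, so
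$\delta_c(g'X,e_1)\leq2$. By symmetry $\delta_c(gX,e_1)\leq2$.
\end{proof}

We call a tower \emph{tight} if for $1\leq m\leq n$:
\begin{itemize}
 \item[(T3)] $1$ is a $30$-gate for $c_m$ with respect to the tower
 $c_1,\dots,c_{m-1}$;
 \item[(T4)] $\delta_e(X,c_m)\leq6$ for every $e\in\F\setminus W_{m-1}$ that
 crosses $c_m$.
\end{itemize}

\begin{prop}\label{prop:extend}
Let $c_1,\dots,c_n$ be a tight tower, and suppose that $1$ is a $20$-gate for
$c\in\F\setminus W_n$. Then $c_1,\dots,c_n,c$ is a tower.
\end{prop}
\begin{proof}
Condition (T1) follows from Lemmas \ref{lem:stab} and \ref{lem:sep}. To check
(T2), let $x\in K_n\{X,c_1,\dots,c_n,c\}$ cross $c$. By Lemma \ref{lem:two}, it
suffices to find a $20$-gate $g$ for $c$ with $\delta_c(x,gX)\leq8$. Put
\[Q=\{a\in W_n:\ a\text{ crosses }c\text{ and }I(x,a)\leq I(x,c)\}.\]
If $x\in W_n$, then $x\in Q$. If $x\in K_nc$, then the circle given by Lemma
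\ref{lem:sep} for the pair $x,c$ lies in $Q$, by \eqref{eq:B}.

\emph{The case $Q=\emptyset$.} By the above, $x=gX$ for some $g\in K_n$. Every
$e\in W_n$ crossing $c$ satisfies $I(x,c)<I(x,e)$, so $\delta_e(x,c)\leq2$. By
\eqref{eq:noexit}, $g$ is a $20$-gate for $c$, and $\delta_c(x,gX)\leq1$.

\emph{The case $Q\neq\emptyset$.} Choose $a\in Q$ with $I(a,c)$ smallest. Then
$\delta_c(x,a)\leq2$. We claim that
\begin{equation}\label{eq:last}
 \delta_e(a,c)\leq4\quad\text{for every $e\in W_n$ crossing both $a$ and $c$.}
\end{equation}
Indeed, if $e\in Q$, then $I(c,a)\leq I(c,e)$, so $\delta_e(c,a)\leq2$. If
$e\notin Q$, then $I(x,a)\leq I(x,c)<I(x,e)$, so both $\delta_e(x,a)$ and
$\delta_e(x,c)$ are at most $2$.

Write $a=gc_k$ with $g\in K_n$ and $k\leq n$. Every such $g$ is a $30$-gate for
$a$. At levels $m<k$ this is (T3). At levels $m\geq k$ it follows from
\eqref{eq:noexit}, since $a$ is a member of $gK_{m-1}$.

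Now perform steps on $g$ for the circle $c$ and $\rho=20$. By \eqref{eq:last}, a
$20$-exit towards $c$ that crosses $a$ would be a $30$-exit towards $a$. So the
wall used in a step misses $a$, and the equality $a=gc_k$ survives each step. By
Lemma \ref{lem:steps} we reach a $20$-gate $g$ for $c$ with $a=gc_k$. Since
$g^{-1}c\notin W_n$, condition (T4) gives $\delta_c(gX,a)\leq6$. Therefore
$\delta_c(x,gX)\leq8$.
\end{proof}

\begin{prop}\label{prop:exhaust}
There is a finite or infinite sequence $c_1,c_2,\dots$ whose finite initial
segments are tight towers and which satisfies $\bigcup W_n=\F$. In particular,
$\bigcup K_n=K$.
\end{prop}
\begin{proof}
We start from the empty tower. Let $c_1,\dots,c_n$ be a tight tower, and let
$y_0\in\F\setminus W_n$ have the smallest intersection number with $X$. We will
extend the tower to a tight tower with $y_0\in W_l$. This suffices, since only
finitely many circles have bounded intersection number with $X$.

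Let $g\in K_n$ be a $40$-gate for $y_0$, and put $y=g^{-1}y_0$ and
$X'=g^{-1}X$. We claim that $1$ is a $40$-gate for $y$ with respect to
\emph{every} tower extending $c_1,\dots,c_n$. Only the levels $m>n$ need to be
checked. A wall $e$ of the cell $K_{m-1}$ is not in $W_n$. So by the choice of
$y_0$ we have $I(X',y)\leq I(X',e)$, and $\delta_e(X',y)\leq2$ if $e$ crosses
$y$. As $X'$ is a member of this cell, the claim follows from \eqref{eq:noexit}.

Put
\[P=\{e\in\F:\ e\text{ crosses }y\text{ and }\delta_e(X,y)>4\}.\]
This set is finite by \eqref{eq:B}. Suppose that we have a tight extension
$c_1,\dots,c_l$ with $y\notin W_l$. If $P\subseteq W_l$, then $c_{l+1}=y$
satisfies (T3) and (T4), and Proposition \ref{prop:extend} finishes the proof.

Otherwise let $c\in P\setminus W_l$ have the smallest intersection number with
$X$. Suppose that $e\in\F$ crosses $c$ and $\delta_e(X,c)>2$. Then
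$I(X,e)<I(X,c)$, so $\delta_c(X,e)\leq2$. As $c\in P$, we get $\delta_c(y,e)>2$,
and so $I(y,c)<I(y,e)$. To sum up,
\begin{equation}\label{eq:inherit}
 \delta_e(X,c)>2\ \Longrightarrow\
 I(X,e)<I(X,c),\ \ e\text{ crosses }y,\ \ \delta_e(y,c)\leq2.
\end{equation}

We check that $c_{l+1}=c$ satisfies (T3) and (T4). Let $e$ be a $30$-exit towards
$c$ from a cell $K_{m-1}$, $m\leq l$. Then $\delta_e(X,c)>2$ by
\eqref{eq:noexit}. By \eqref{eq:inherit}, $e$ is a $40$-exit towards $y$, which
is impossible. This proves (T3). If $\delta_e(X,c)>6$, then \eqref{eq:inherit}
gives $e\in P$ and $I(X,e)<I(X,c)$, so $e\in W_l$. This proves (T4).

By Proposition \ref{prop:extend}, $c_1,\dots,c_l,c$ is a tight tower. The set
$P\setminus W_l$ has become smaller, so after finitely many repetitions $y$, and
with it $y_0$, lies in $W_l$.
\end{proof}

We fix such a sequence for the rest of the paper.

\section{Short loops of arcs}\label{sec:loop}
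A loop that cannot be bent has to pass around the pivots of its holonomy. One
pivot accounts for a length of only $71$, and a loss of this kind at each stage
of the induction would make the bound depend on the surface. We avoid the loss
by finding a second circle and adding the two contributions.

\begin{lem}\label{lem:sum}
Let $x_0,\dots,x_m$ be a loop with holonomy $g$, extended to all $i\in\mathbb Z$
by $x_{i+m}=gx_i$. Let $(a_s)_{s\in\mathbb Z}$ be a zigzag with $ga_s=a_{s+q}$,
$q\geq1$. If every $x_i$ crosses every $a_s$, then
\[\sum_{s=1}^{q}\bigl(\delta_{a_s}(a_{s-1},a_{s+1})-5\bigr)\leq m.\]
\end{lem}
\begin{proof}
Fix $i$. A bi-infinite sequence of positive integers is not strictly monotone.
So by Lemma \ref{lem:pp} there is an integer $\pi(i)$ such that
\[I(x_i,a_{s-1})\leq I(x_i,a_s)\iff s>\pi(i).\]
Thus $\delta_{a_s}(x_i,a_{s-1})\leq2$ if $\pi(i)<s$, and
$\delta_{a_s}(x_i,a_{s+1})\leq2$ if $\pi(i)>s$.

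Since $\pi(i+m)=\pi(i)+q$, there is a smallest index $i_s$ with
$\pi(i_s)\geq s$. We have $i_s\leq i_{s+1}$ and $i_{s+q}=i_s+m$. Moreover,
$\pi(i_s-1)<s<\pi(i_{s+1})$. By Lemma \ref{lem:delta}(2),
\[\delta_{a_s}(a_{s-1},a_{s+1})\leq2+(i_{s+1}-i_s+1)+2.\]
It remains to sum over $s$.
\end{proof}

\begin{prop}\label{prop:L}
Statement \textup{(L)} holds for $(S,\F)$.
\end{prop}
\begin{proof}
Take a loop of length $m<100$, and choose $n$ such that its holonomy lies in
$K_n$. Consider all loops obtained from it by bendings along circles of $W_n$,
and suppose that none has trivial holonomy. Choose one of these loops, and a
$K_n$-conjugate
\[w=u_1z^{j_1}\cdots u_rz^{j_r},\qquad z=z_{c_l},\quad u_i\in K_{l-1},\]
of its holonomy $g$, so that the triple
\[\bigl(l,\ r,\ \|c_l,u_1c_l\|_{l-1}\bigr)\]
is lexicographically smallest. Translating all the loops by an element of $K_n$,
we may assume that $g=w$. Note that $(l,r)=\|g\|_n$.

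Extend the loop by $x_{i+m}=gx_i$. If $f\in W_n$ misses $x_{i+km}$, where
$0\leq i<m$, then $g^{-k}f$ misses $x_i$. So for any $j$, a bending turns the
holonomy into a conjugate of $z_f^jg$. By \eqref{eq:reduce} and minimality,
every pivot of $g$ crosses every $x_i$.

In case (a) this gives $\delta_{c_l}(x_0,gx_0)\leq m<100$, contrary to
Proposition \ref{prop:rot}.

In case (b), apply Lemma \ref{lem:sep} to the tower $c_1,\dots,c_{l-1}$ and the
pivots $e_0=c_l$ and $e_1=u_1c_l$. We obtain $f\in W_{l-1}$ with
$\delta_f(e_0,e_1)\geq36$, and an integer $j$ such that the expression
\[z_f^jg=(z_f^ju_1)z^{j_1}\cdots u_rz^{j_r}\]
has a smaller triple. Hence $f$ crosses every $x_i$, and so does every $g^kf$.

For each $k$, insert $g^kf$ into the sequence of pivots between $e_{kr}$ and
$e_{kr+1}$. The circle $g^kf$ is a member of the cell $g^kK_{l-1}$, which lies
between these two pivots in $T_l$. By \eqref{eq:76}, the new sequence is a
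zigzag with angles at least $76$ at the pivots and at least $36$ at the inserted
terms. Lemma \ref{lem:sum} gives $m\geq71r+31\geq102$, a contradiction.
\end{proof}

\section{Powers of twists without deep relations}\label{sec:main}
\begin{tw}\label{thm:main}
Let $\F$ be a twisting family on a compact surface $S$, orientable or not, whose
components have negative Euler characteristic. Then the group
$K=\gen{z_e:e\in\F}$ is defined by the conjugation relations \eqref{eq:conj}. In
particular, this holds for the group generated by the $N$-th powers of all Dehn
twists, for every $N\geq300$.
\end{tw}
\begin{proof}
Let $G$ be the group with generators $Z_e$, $e\in\F$, and relations
\eqref{eq:conj}. It maps onto $K$, hence acts on $\F$. The relations imply
\begin{equation}\label{eq:G}
 wZ_ew^{-1}=Z_{w(e)}^{\pm1}\qquad\text{for all }w\in G.
\end{equation}

We define homomorphisms $\phi\colon K_m\to G$ with $\phi(z_{c_k})=Z_{c_k}$ by
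induction on $m$. Suppose that $\phi$ is defined on $K_{m-1}$. By Lemma
\ref{lem:stab}, $C_m$ is generated by elements $z_e$ where $e\in W_{m-1}$ misses
$c_m$. By \eqref{eq:G} we have $\phi(z_e)=Z_e^{\pm1}$, and this commutes with
$Z_{c_m}$ by \eqref{eq:conj}. So $\phi$ extends to $K_m$ by Lemma
\ref{lem:amalgam}.

By Proposition \ref{prop:exhaust} we obtain a section $\phi\colon K\to G$ of the
map $G\to K$. By \eqref{eq:G} its image contains every $Z_e$. So $G\cong K$. This
proves (P), and together with Proposition \ref{prop:L} it completes the
induction begun in Section \ref{sec:pre}.
\end{proof}

\begin{cor}\label{cor:H1}
Let $S$ be closed and orientable of genus at least $2$, and let $K$ be generated
by the $N$-th powers of all Dehn twists, $N\geq300$. Then $H_1(K)$ is free
abelian of infinite rank.
\end{cor}
\begin{proof}
By Lemma \ref{lem:amalgam}, $H_1(K)$ is free abelian on the classes of the
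$z_{c_m}$. Suppose that the sequence is finite, with last term $e_0=c_n$. Then
every circle is a member of some cell of $T_n$.

Let $y$ be a circle crossing $e_0$. Take a shortest path
$e_0,A_0,e_1,\dots,e_r,A_r$ in $T_n$ such that $y$ is a member of $A_r$. If
$r\geq1$, then $y$ crosses $e_r$, for otherwise $z_{e_r}$ would fix $y$ and $y$
would be a member of $A_{r-1}$. So $y,e_r,\dots,e_0$ is a zigzag by
\eqref{eq:76}. By Lemma \ref{lem:pp}, $I(y,e_1)<I(y,e_0)$, and hence
$\delta_{e_0}(y,e_1)\leq2$. Therefore, for any $r\geq0$, \eqref{eq:cell} gives
$\delta_{e_0}(z_{e_0}^jX,y)\leq14$ for some $j$.

Apply this to $y$ and to $t_{e_0}^{150}y$. We get
$\delta_{e_0}(y,t_{e_0}^{150+jN}y)\leq28$ for some $j$. But $|150+jN|\geq150$,
so this number is at least $50$ by Proposition \ref{prop:rot}.
\end{proof}

\begin{uw}
The description of $H_1(K)$ shows that the $c_m$ lie in distinct $K$-orbits. So
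they form a set of orbit representatives for which the $z_{c_m}$ generate all of
$K$. A further conjecture in \cite{Funar} says that the powers of twists about
orbit representatives generate a right-angled Artin group. In genus at least $3$
the group $K$ is not such a group \cite{CLM}. Thus for $N\geq300$ that conjecture
cannot hold for every choice of representatives.
\end{uw}

The next consequence needs a bound that does not depend on the surface.

\begin{cor}\label{cor:inf}
Let $\Sigma$ be a connected surface of infinite type without boundary, and let
$N\geq300$. Consider all two-sided simple closed curves that bound no disc,
once-punctured disc or M\"obius strip. The subgroup of $\M(\Sigma)$ generated by
the $N$-th powers of twists about them is defined by the relations
\eqref{eq:conj}.
\end{cor}
\begin{proof}
Let $w$ be a word in the generators that is trivial in $\M(\Sigma)$. Choose a
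compact connected $\pi_1$-injective subsurface $S$, so large that all the curves
in $w$ are circles of $S$. Distinct circles of $S$ are not homotopic in $\Sigma$,
so $w$ fixes every circle of $S$. Every two-sided circle of $S$ is crossed by
some circle. Hence $w=1$ in $\M(S)$ by Lemma \ref{lem:stab}, and Theorem
\ref{thm:main} applies.
\end{proof}

\section{Compactified moduli spaces}\label{sec:DM}
Now let $S$ be connected and orientable, let $\Gamma$ be its pure
(orientation-preserving) mapping class group, and let $K$ be generated by the
$N$-th powers of all Dehn twists, $N\geq300$. Let $\Aug$ be the augmented
Teichm\"uller space, with the boundary components regarded as punctures. We use
the following standard facts \cite{Wolpert,HK}.
\begin{itemize}
 \item With the Weil--Petersson metric, $\Aug$ is a complete CAT(0) space on
 which $\Gamma$ acts by isometries. The quotient is the Deligne--Mumford space
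 $\overline M$.
 \item The set $\Aug_e$ of points at which a circle $e$ is pinched is nonempty,
 closed and convex, and $t_e$ fixes it pointwise.
 \item Let $\sigma$ be the set of circles pinched at $Y\in\Aug$. The stabiliser
 of $Y$ contains $\gen{t_e:e\in\sigma}$ with finite index. A small ball about $Y$
 is disjoint from its translates by all elements not fixing $Y$. The quotient of
 this ball by $\gen{t_e^N:e\in\sigma}$ is a manifold, by Fenchel--Nielsen
 coordinates.
\end{itemize}
These quotients are the charts of the orbifold $\overline M[N]$, which has order
$N$ along the boundary divisor. It was studied by Eyssidieux and Funar \cite{EF}.

Call a subgroup $G\subseteq\Gamma$ \emph{good} if $\Aug/G$ is weakly contractible.

\begin{lem}\label{lem:tree}
Let $G\subseteq\Gamma$ act on a tree $T$ without inversions. Suppose that $T/G$
is a tree, that all vertex and edge stabilisers are good, and that the stabiliser
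in $G$ of each point of $\Aug$ fixes a vertex. Then $G$ is good.
\end{lem}
\begin{proof}
Give $T$ the path metric and put $Z=(\Aug\times T)/G$. Cover $Z$ by the preimages
of the open $2/3$-balls about the vertices of $T/G$. These sets and their nonempty
intersections are homotopy equivalent to quotients of $\Aug$ by vertex and edge
stabilisers, and the nerve of the cover is $T/G$. By the theorems of van Kampen
and Mayer--Vietoris, $Z$ is weakly contractible.

It suffices to find a continuous equivariant map $\psi\colon\Aug\to T$, since
then $\Aug/G$ is a retract of $Z$. Cover the metric space $\Aug/G$ by the images
of small balls $D_i$ with centres $Y_i$, as in the third fact above. Take a
locally finite partition of unity $(\lambda_i)$ subordinate to this cover. Choose
a vertex $v_i$ fixed by the stabiliser of $Y_i$, and let $\psi_i$ be equal to
$gv_i$ on $gD_i$ for $g\in G$. Define $\psi(Y)$ as the unique point of $T$
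minimising $\sum_i\lambda_i(Y)\,d(\,\cdot\,,\psi_i(Y))^2$. This map is continuous
and equivariant.
\end{proof}

\begin{tw}\label{thm:DM}
For $N\geq300$, in every genus and with any number of punctures, $\Aug/K$ is a
contractible manifold. It is the universal cover of the orbifold
$\overline M[N]$. In particular,
$H^*(\Gamma/K;\mathbb Q)\cong H^*(\overline M;\mathbb Q)$.
\end{tw}
\begin{proof}
\emph{Stabilisers of points.} Let $\sigma$ be the set of circles pinched at $Y$.
We claim that the stabiliser of $Y$ in $K_n$ is $\gen{z_e:e\in\sigma\cap W_n}$.
Let $1\neq g\in K_n$ fix $Y$. Some power $g^k$, $k\geq1$, is a product of twists
about $\sigma$, so it fixes every circle missing $\sigma$. By Lemma
\ref{lem:stab}, a pivot of $g$ misses all such circles, and therefore belongs to
$\sigma$. The claim follows from \eqref{eq:reduce} by induction.

Thus the stabiliser of $Y$ in $K$ is $\gen{z_e:e\in\sigma}$. So $\Aug/K$ is a
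manifold covering the orbifold $\overline M[N]$, and $\Gamma/K$ acts on it
properly discontinuously. Moreover, each $z_e$ with $e\in W_n$ fixes a vertex of
$T_n$. Hence the stabiliser of $Y$ in $K_n$, being generated by finitely many
commuting elements of this kind, fixes a vertex of $T_n$.

\emph{The groups $K_n(E)$ are good for all finite sets $E$ of circles.} We use
induction on $n$. The trivial group is good. For $n\geq1$, the group $G=K_n(E)$
acts on $T_n$. By Lemma \ref{lem:stab} it is generated by elements that fix
vertices, so $T_n/G$ is a tree \cite{Serre}.

The stabilisers in $G$ of the cell $vK_{n-1}$ and of the edge from it to $e=vc_n$
are conjugate to $K_{n-1}(v^{-1}E)$ and $K_{n-1}(v^{-1}E\cup\{c_n\})$. They are
good by induction. Let $G'$ be this edge stabiliser. If $e$ crosses a circle of
$E$, then the stabiliser of $e$ equals $G'$, by Lemma \ref{lem:amalgam} and
Proposition \ref{prop:rot}. Otherwise it equals $G'\times\gen{z_e}$. The geodesic
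retraction of $\Aug$ onto $\Aug_e$ is equivariant, so
\[\Aug/(G'\times\gen{z_e})\simeq\Aug_e/G'\simeq\Aug/G'.\]
Thus all stabilisers are good, and $G$ is good by Lemma \ref{lem:tree}.

\emph{The group $K$ is good.} This is clear if $K=K_n$ for some $n$. Otherwise
$K$ acts on the tree with vertices $gK_n$ and edges from $gK_n$ to $gK_{n+1}$. The
quotient is a ray, and all stabilisers are conjugates of the good groups $K_n$.
The stabiliser of a point of $\Aug$ is finitely generated, so it lies in some
$K_n$. By Lemma \ref{lem:tree}, the manifold $\Aug/K$ is weakly contractible,
hence contractible.
\end{proof}

\end{document}
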